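\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\nn}[1]{|||#1|||}
\newcommand{\hb}{\bar h}
\newcommand{\eps}{\varepsilon}
\newcommand{\fb}{\mathfrak b}
\newcommand{\vm}{v_{\text{\o}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Thermal Equilibrium for the Einstein-Boltzmann System]{Codimension One Asymptotic Stability of Thermal Equilibrium for the Einstein-Boltzmann System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Einstein-Boltzmann system for massless hard balls near the Einstein static universe filled with a relativistic Maxwellian. No symmetry is assumed. We show that Eddington's homogeneous mode is the only instability of this equilibrium. A small perturbation either leaves along that mode, or it is future geodesically complete and returns to equilibrium faster than any power of time. The second alternative holds on a set of data of codimension one. The background is spatially compact and does not expand, so the decay, including that of the gravitational waves, is produced by the collisions.
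\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A gas of colliding particles and the gravitational field which it generates are governed by the Einstein-Boltzmann system
\begin{equation}\label{EB}
\Ric(g)-\tfrac12R(g)\,g+\Lambda g=T,\qquad \mathcal XF=p^0\,Q(F,F).
\end{equation}
Here $F\ge0$ is a function on the mass shell, $\mathcal X$ generates the geodesic flow, $Q$ is the collision operator, and $T_{\mu\nu}=\int Fp_\mu p_\nu\,dp/p^0$. The units are such that $8\pi G=c=1$. We consider massless particles and $\Lambda>0$.

The H-theorem suggests that a gas in a closed container relaxes to a Maxwellian. In special relativity the simplest container is a periodic box. In general relativity it is a closed universe, and the corresponding equilibrium is the Einstein static universe $\mathbb R\times\mathbb S^3$ filled with a Maxwellian. We ask whether relaxation still takes place when the geometry of the container is itself dynamical.

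\subsection{A Brief History of the Problem}
On a flat periodic box, the asymptotic stability of the relativistic Maxwellian was proved by Glassey and Strauss \cite{GS} for hard potentials. Strain \cite{S} proved it for soft potentials, with decay of any polynomial order. Guo \cite{Guo} included a self-consistent electromagnetic field in the Newtonian problem, and Guo and Strain \cite{GuoS} did so in the relativistic one. Recently Strain, Taylor and Velozo Ruiz \cite{STV} treated massless hard balls near equilibrium on prescribed FLRW spacetimes. In all of these works the metric is given.

Local solutions of \eqref{EB} were constructed by Bancel and Choquet-Bruhat \cite{BCB} under an implicit condition on the kernel. Lee and Rendall \cite{LR} pointed out the difficulty of including physical kernels. For spatially homogeneous global solutions see \cite{LN} and its references. The classical stability theorems for the Einstein equations without symmetry obtain their decay from dispersion \cite{CK,T,LT,FJS} or from expansion \cite{Fr,Rin}. Neither is available near a static solution with compact slices.

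The linear theory of the Einstein static universe is old. Eddington \cite{Edd} found that it is unstable to homogeneous perturbations. For a perfect fluid whose squared sound speed exceeds $1/5$, the inhomogeneous modes are neutrally stable \cite{Har,Gib,BEMT}, and Gibbons \cite{Gib} related this to the entropy. Hawking \cite{Haw} observed that viscosity damps gravitational waves. According to the kinetic calculation in \cite{BPP}, this damping becomes weak at high frequency. We know of no earlier nonlinear convergence theorem near this spacetime without symmetry.

\subsection{Notation}
Momenta are written in an orthonormal frame, with $p^0=|p|$ and $\hat p=p/p^0$. Put $\mathsf s=2(p^0q^0-p\cdot q)$ and $\vm=\mathsf s/(p^0q^0)=2(1-\hat p\cdot\hat q)$. Then
\begin{equation}\label{Q}
Q(F,G)=Q^+-Q^-=\int_{\mathbb R^3}dq\int_{\mathbb S^2}d\omega\ \vm\,\sigma\,[F(p')G(q')-F(p)G(q)].
\end{equation}
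The null vectors $p',q'$ satisfy $p'^\mu+q'^\mu=p^\mu+q^\mu$, and $\omega$ is the direction of $p'$ in the center of momentum frame. Equivalently,
\begin{equation}\label{delta}
d\omega=2\,\delta^{(4)}(p^\mu+q^\mu-p'^\mu-q'^\mu)\frac{dp'}{p'^0}\frac{dq'}{q'^0}.
\end{equation}
Thus $\vm\,dp\,dq\,d\omega$ is invariant under $(p,q)\leftrightarrow(p',q')$. The letter $Z$ denotes any of the Lorentz generators
$$B_i=p^0\partial_{p^i},\qquad R_{ij}=p^i\partial_{p^j}-p^j\partial_{p^i}.$$
They span a Lie algebra and have bounded divergence. They map polynomials in $\hat p$ to polynomials in $\hat p$.

Let $\hb$ be the unit round metric on $\mathbb S^3=SU(2)$. The symbols $\nabla$, $\Delta$, $\dv$, $\tr$ refer to $\hb$. Let $E_i$ be a left invariant orthonormal frame, so that $\nabla_{E_i}E_j=\epsilon_{ijl}E_l$, and let $Y_i$ be a right invariant one. We identify tensors with their components in the frame $E_i$. The $Y_i$ are Killing fields which commute with the $E_j$. They therefore commute with every operator naturally associated with $\hb$.

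We write the spacetime metric as
$$g=-N^2dt^2+h_{ab}(dx^a+X^adt)(dx^b+X^bdt).$$
Let $k$ be the second fundamental form of the slices, $\tau=\tr_hk$, and $D$ the connection of $h$. For momenta we use the unit normal together with $e_i=(h^{-1/2})_{ia}E_a$. In this frame set
$$(\rho,\ j,\ S)=\int p^0\,(1,\ \hat p,\ \hat p\otimes\hat p)\,F\,dp .$$
We impose the gauge of Andersson and Moncrief \cite{AM}, with two normalizations:
\begin{equation}\label{gauge}
\begin{gathered}
\tau=\tau(t),\qquad V^c:=h^{ab}\big(\Gamma(h)-\Gamma(\hb)\big)^c_{ab}=0,\\
\int(N-1)\,dV_h=0,\qquad X\perp\text{Killing fields of }\hb .
\end{gathered}
\end{equation}
Since $T$ is trace free, the Einstein equations then read
\begin{gather}
(\partial_t-\mathcal L_X)h=2Nk,\label{hev}\\
(\partial_t-\mathcal L_X)k=D^2N+N\big(-\Ric(h)+2k\cdot k-\tau k+S+\Lambda h\big),\label{kev}\\
R(h)-|k|_h^2+\tau^2=2\rho+2\Lambda,\qquad \dv_hk=-j,\label{constr}\\
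\Delta_hN=N\big(|k|_h^2+\rho-\Lambda\big)+\dot\tau .\label{lapse}
\end{gather}
The Boltzmann equation becomes $\mathcal VF=NQ(F,F)$, where
\begin{equation}\label{V}
\mathcal V=\partial_t+N\hat p^ie_i-X-\big(e_iN+Nk(e_i,e_j)\hat p^j\big)B_i+\varpi^{ij}R_{ij}.
\end{equation}
The last term contains the rotation coefficients of the frame $e_i$. Their round part does not contribute, because $\epsilon_{ijl}p^ip^j=0$. We will use that
\begin{equation}\label{b}
\mathcal Vp^0=-\fb\,p^0,\qquad \fb:=Nk(e_i,e_j)\hat p^i\hat p^j+\hat p^ie_iN .
\end{equation}

By rescaling lengths and momenta, which only changes the value of $\sigma$, we may take $\Lambda=3/2$ and unit temperature. The equilibrium is then
\begin{equation}\label{ES}
\bar g=-dt^2+\hb,\qquad J=\frac{e^{-p^0}}{16\pi},\qquad \int\big(1,\,p^0,\,(p^0)^2\big)J\,dp=\Big(\frac12,\,\frac32,\,6\Big).
\end{equation}

\section{Statement of the Main Results}

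We perturb \eqref{ES} by writing
$$h=\hb+\gamma,\qquad N=1+\phi,\qquad F=J+G=J+\sqrt J f,\qquad u=(\gamma,k,\phi,X,G).$$
The moments of $f$ are
\begin{equation}\label{mom}
(\mathsf n,\ r,\ j,\ \Pi)=\int\big(1,\ p^0,\ p,\ p^0(\hat p\otimes\hat p-\tfrac13I)\big)\sqrt J f\,dp .
\end{equation}
In particular $r=\rho-\Lambda$. We write $\bar r$ and $\bar{\mathsf n}$ for the averages over $(\mathbb S^3,\hb)$. The growing and decaying homogeneous modes are measured by
$$z_\pm=\tau\mp\bar r/\sqrt2 .$$

\subsection*{Hypothesis on the collision kernel}
\emph{The cross-section $\sigma$ in \eqref{Q} is a positive constant, of arbitrary size. This is the hard ball case.}

\medskip

Let $\|\cdot\|$ be the norm of $L^2(\mathbb S^3)$ or of $L^2(\mathbb S^3\times\mathbb R^3)$, with inner product $(\cdot,\cdot)$. Define
$$\|f\|_n^2=\sum_{|\alpha|\le n}\|Y^\alpha f\|^2,\qquad \|G\|_{n,\lambda}^2=\sum_{|\alpha|+|\beta|\le n}\|e^{\lambda p^0}Y^\alpha Z^\beta G\|^2,$$
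where $Y^\alpha$ and $Z^\beta$ run over all products of the indicated length. Along a solution we set
\begin{gather}
\lambda(t)=\frac34-\int_0^t\sup_{x,p}|\fb(s)|\,ds,\label{lam}\\
\nn{u}_n=\|\gamma\|_{n+1}+\|k\|_n+\|\phi\|_{n+2}+\|X\|_{n+2}+\|G\|_{n,\lambda(t)} .\notag
\end{gather}
In our theorems $\lambda(t)\ge5/8$ at all times. Constants may depend on $\sigma$.

A smooth triple $\mathcal I=(h,k,F_0)$ on $\mathbb S^3$ is called \emph{admissible} if it satisfies \eqref{constr}, $\tr_hk$ is constant, $F_0\ge0$, $\|F_0-J\|_{n,3/4}<\infty$ for all $n$, and
\begin{equation}\label{number}
\int_{\mathbb S^3}\int_{\mathbb R^3}F_0\,dp\,dV_h=\pi^2 .
\end{equation}
The number of particles is conserved, and it determines the temperature of the equilibrium. Condition \eqref{number} only says that we compare with the right one. The \emph{size} of $\mathcal I$ is
$$\|h-\hb\|_{101}+\|k\|_{100}+\|F_0-J\|_{100,3/4}.$$
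The Appendix shows that small admissible data have a unique maximal future development, with $F\ge0$, in which \eqref{gauge} can be imposed near the initial surface.

\begin{theorem}\label{main}
\emph{(Trichotomy)} There are $\delta_0,\eps_0,C>0$ such that, for admissible data of size at most $\eps\le\eps_0$, exactly one of the alternatives $(\mathrm S)$, $(\mathrm E_+)$, $(\mathrm E_-)$ holds.

$(\mathrm S)$ The solution exists in the gauge \eqref{gauge} for all $t\ge0$ and is future causally geodesically complete. It satisfies
$$|z_+(t)|<\delta_0,\qquad \nn{u(t)}_{100}\le C\eps,\qquad \nn{u(t)}_{55}\le C\eps(1+t)^{-2}.$$
Moreover, for all $n,d\ge0$ there is a constant $C_{n,d}$, depending on the data, such that
\begin{equation}\label{rapid}
\nn{u(t)}_n\le C_{n,d}(1+t)^{-d}.
\end{equation}

$(\mathrm E_\pm)$ There is a first time $t_*<\infty$ at which $|z_+|=\delta_0$, and $z_+(t_*)=\pm\delta_0$. The solution exists in the gauge \eqref{gauge} up to $t_*$, and at that time
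$$\Big\|h-\Big(1\pm\frac{\delta_0}{3\sqrt2}\Big)\hb\Big\|_{56}+\Big\|k\mp\frac{\delta_0}6\hb\Big\|_{55}\le C(\eps+\delta_0^2).$$
\end{theorem}

So every solution which remains close to \eqref{ES} converges to it. The only way to leave is by an almost homogeneous expansion or contraction.

Our second theorem shows that $(\mathrm S)$ has codimension one. Fix a radial $\chi\in C_c^\infty(\mathbb R^3\setminus0)$ with $\int\chi\,dp=0$ and $\int p^0\chi\,dp=1$. We change the mean curvature of $\mathcal I$ by setting
$$\mathcal I_\xi=\Big(h,\ k+\frac\xi3h,\ F_0+\frac{2\tau\xi+\xi^2}3\chi\Big).$$
These data satisfy \eqref{constr} and \eqref{number}. When $\mathcal I$ and $\xi$ are small they are admissible, since the Sobolev inequality gives $F_0\ge J/2$ on the support of $\chi$.

\begin{theorem}\label{codim}
\emph{(Codimension One)} There are $C_1,\eps_1>0$ with the following property. If $\mathcal I$ is admissible and of size at most $\eps\le\eps_1$, then there is exactly one $\xi_*\in[-C_1\eps,C_1\eps]$ for which $\mathcal I_{\xi_*}$ satisfies $(\mathrm S)$. In this interval $(\mathrm E_+)$ holds for $\xi>\xi_*$ and $(\mathrm E_-)$ holds for $\xi<\xi_*$.
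\end{theorem}

The gravitational part of the data is free. Indeed, take any smooth $(h,k)$ close to $(\hb,0)$ in $H^{102}\times H^{101}$ with $\tr_hk$ constant, and define $r$ and $j$ by \eqref{constr}. Choose a radial $\chi_0\in C_c^\infty(\mathbb R^3\setminus0)$ with $\int\chi_0\,dp=1$ and $\int p^0\chi_0\,dp=0$. Then
$$F_0=J+(r+3j\cdot\hat p)\chi+a\chi_0$$
is admissible for a suitable small constant $a$. The solutions in $(\mathrm S)$ therefore include ones with arbitrary small gravitational waves. We make no claim about times after $t_*$, or about massive particles. We have not tried to reduce the number of derivatives.

The proof has three ingredients. The first is an exact energy identity for the linearized system. Gravitational attraction enters this energy with a negative sign. It is dominated by the entropy once the constraints have removed the first spherical harmonics. The collisions are essential here, since for $\sigma=0$ the energy is conserved.

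The second is an observability inequality, in the spirit of the condition of Shizuta and Kawashima \cite{SK}. It shows that the non-equilibrium part of $f$ controls the rest of the perturbation, including the gravitational waves. The resulting decay loses derivatives. The Maxwell field in \cite{Guo} is also dissipated indirectly, and the trade of derivatives for decay is familiar from \cite{SG}.

The third is a bound for the highest derivatives. The Einstein equations are quasilinear, and at top order we have no decay, so even a small quadratic error in the energy estimate would be fatal. We correct the exact linear energy so that only cubic errors with an integrable factor remain. Pairing a bounded high norm with a decaying low norm follows Guo and Tice \cite{GT}. Time dependent weights like \eqref{lam} appear, for example, in \cite{DYZ}.

Section \ref{sL} contains the linear theory and Section \ref{sN} the nonlinear estimates. Theorem \ref{main} is proved in Sections \ref{sSlow} and \ref{sRapid}, and Theorem \ref{codim} in Section \ref{sCodim}. The local theory is in the Appendix.

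\section{Linear $L^2$ Bounds and Decay}\label{sL}

We first state the results of this section and then prove them in order. Write $|G|_\lambda$ for the $L^2(\mathbb R^3)$ norm of $e^{\lambda p^0}G$.

\begin{lemma}\label{Lbil}
For $\lambda\ge\lambda_0>0$ we have $|Q^\pm(F,G)|_\lambda\le C_{\lambda_0}|F|_\lambda|G|_\lambda$. Furthermore
\begin{equation}\label{chain}
ZQ^\pm(F,G)=Q^\pm(ZF,G)+Q^\pm(F,ZG)-\frac{Zp^0}{p^0}Q^\pm(F,G).
\end{equation}
\end{lemma}

For massive particles \eqref{chain} is the chain rule of Cao and Li \cite{CL}. The linearized collision operator is
$$Lf=-J^{-1/2}\big(Q(J,\sqrt Jf)+Q(\sqrt Jf,J)\big)=\nu f-Kf,$$
with constant collision frequency $\nu=4\pi\sigma$. Let $\mathbf P$ be the orthogonal projection of $L^2(\mathbb R^3)$ onto the span of $\sqrt J$, $p^i\sqrt J$, $p^0\sqrt J$, and put $f^\flat=f-\mathbf Pf$. The next two lemmas are of a standard type; compare \cite{S,STV}.

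\begin{lemma}\label{LK}
Given $\eta>0$ we can write $K=K_c+K_s$. The kernel of $K_c$ is a finite sum of products of functions in $C_c^\infty(\mathbb R^3\setminus0)$, and $|K_sf|_\mu\le\eta|f|_\mu$ for all $\mu\in[0,1/4]$.
\end{lemma}

\begin{lemma}\label{Lco}
The operator $L$ is bounded and self-adjoint on $L^2(\mathbb R^3)$, and $L\mathbf P=0$. There is $c>0$ such that $(Lf,f)\ge c\|f^\flat\|^2$.
\end{lemma}

We recall some geometry of $\mathbb S^3$. The eigenvalues of $-\Delta$ on functions are $l(l+2)=0,3,8,\dots$. Let $\mathcal H_1$ be the eigenspace of $3$. On vector fields, the kernel of $\Delta+2$ consists of the Killing fields. Put
$$\mathcal DW=\mathcal L_W\hb-\tfrac23(\dv W)\hb .$$
The kernel $\mathcal C$ of $\mathcal D$ is spanned by the Killing fields and $\nabla\mathcal H_1$.

A tensor is called TT if it is symmetric, trace free and divergence free. By York's decomposition \cite{Y}, each symmetric tensor is the orthogonal sum of a TT tensor, an element of the range of $\mathcal D$, and a pure trace. The projection $\Theta$ onto the TT part is a pseudodifferential operator of order zero.

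For $j\perp\mathcal C$, let $\mathcal Mj$ be the element of the range of $\mathcal D$ with $\dv\mathcal Mj=-j$. The operator $\mathcal M$ has order $-1$. We extend $\mathcal M$, $\Delta^{-1}$ and $(\Delta+3)^{-1}$ by zero on $\mathcal C$, on the constants, and on $\mathcal H_1$, respectively.

Let $\mathcal F$ be the finite dimensional space spanned by
$$\sqrt J,\qquad w\,p^0\sqrt J\quad(w\in\mathbb R\oplus\mathcal H_1),\qquad (W\cdot p)\sqrt J\quad(W\in\mathcal C).$$
Thus $f\perp\mathcal F$ means that $\bar{\mathsf n}=0$, $r\perp\mathbb R\oplus\mathcal H_1$ and $j\perp\mathcal C$. Let $\mathbb X$ be the space of triples $U=(\theta,\kappa,f)$, where $\theta,\kappa$ are TT and $f\perp\mathcal F$. We put $\|U\|_n=\|\theta\|_{n+1}+\|\kappa\|_n+\|f\|_n$.

In Section \ref{sN} we will find that the linearized system is $\partial_tU=\mathcal LU$, given by
\begin{equation}\label{lin}
\begin{gathered}
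\partial_t\theta=2\kappa,\qquad \partial_t\kappa=\tfrac12(\Delta-2)\theta+\Theta\Pi,\\
\partial_tf+\hat p^iE_if+Lf=-p^0\sqrt J\,\big(k(\hat p,\hat p)+\hat p\cdot\nabla\phi\big).
\end{gathered}
\end{equation}
In this section $k$ and $\phi$ stand for $k=\kappa+\mathcal Mj$ and $\phi=\Delta^{-1}r$. The energy is
$$\mathcal E[U]=\|f\|^2+\|\kappa\|^2+\tfrac14\big(\theta,(2-\Delta)\theta\big)+\|\mathcal Mj\|^2+\tfrac12\big(r,(\Delta+3)^{-1}r\big).$$

\begin{lemma}\label{Len}
The operator $\mathcal L$ preserves $\mathbb X$. On $\mathbb X$ we have $\mathcal E[U]\approx\|U\|_0^2$, and solutions of \eqref{lin} satisfy
$$\frac d{dt}\mathcal E[U]=-2(Lf,f).$$
\end{lemma}

The $Y_i$ commute with $\mathcal L$. Hence $\mathbb X$ splits into the invariant subspaces $\mathbb X_l$ on which $\sum Y_i^2=-l(l+2)$. With $\ell=1+l$, the norm of $\mathcal L$ on $\mathbb X_l$ is $O(\ell)$.

\begin{lemma}\label{Lobs}
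Every solution of \eqref{lin} in $\mathbb X_l$ satisfies
$$\|U\|_0\lesssim\ell\,\big(\|f^\flat\|+\|\partial_tf^\flat\|+\|\partial_t^2f^\flat\|\big).$$
\end{lemma}

These lemmas lead to the main result of the section.

\begin{theorem}\label{Tlin}
For all integers $n,d\ge0$ and all $U\in\mathbb X$,
$$\|e^{t\mathcal L}U\|_n\le C_{n,d}(1+t)^{-d}\|U\|_{n+18d}.$$
\end{theorem}

\begin{proof}[Proof of Lemma \ref{Lbil}]
Put $\tilde F=e^{\lambda p^0}F$ and $\tilde G=e^{\lambda p^0}G$. Conservation of energy, the bound $\vm\le4$ and the Cauchy-Schwarz inequality give
$$e^{2\lambda p^0}|Q^+|^2\le\Big(\sigma\!\int dq\,d\omega\,\vm e^{-\lambda q^0}|\tilde F(p')\tilde G(q')|\Big)^2\lesssim\int dq\,d\omega\,\vm|\tilde F(p')\tilde G(q')|^2 .$$
Integrate in $p$ and exchange $(p,q)$ with $(p',q')$. For $Q^-$ use $\|G\|_{L^1}\lesssim|G|_\lambda$.

By \eqref{delta}, the bilinear map $p^0Q^\pm$ commutes with Lorentz transformations. Differentiating this fact at the identity gives \eqref{chain}.
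\end{proof}

\begin{proof}[Proof of Lemma \ref{LK}]
We have $K=K_2-K_1$, with kernels $k_1(p,q)=4\pi\sigma\vm\sqrt{J(p)J(q)}$ and, by \eqref{delta},
$$k_2(p,p')=\frac{4\sigma}{p^0p'^0}\int\frac{dq}{q^0}\frac{dq'}{q'^0}\,\delta^{(4)}(p^\mu+q^\mu-p'^\mu-q'^\mu)\,\mathsf s\sqrt{J(q)J(q')} .$$
The spatial delta function sets $q'=q+p-p'$. Use $q^0$, $q'^0$ and the angle $\varphi$ around $p-p'$ as coordinates. Then
$$dq=|p-p'|^{-1}q^0q'^0\,dq^0dq'^0d\varphi,\qquad q^0+q'^0\ge|p-p'| .$$
The remaining delta function fixes $q^0-q'^0$. Since $\mathsf s\le4p^0q^0$ and $\mathsf s\le4p'^0q'^0$, we have $\mathsf s\le2\sqrt{p^0p'^0}\,(q^0+q'^0)$. Therefore
$$0\le k_2(p,p')\lesssim\frac{e^{-3|p-p'|/8}}{\sqrt{|p||p'|}\ |p-p'|}.$$

After conjugation by $e^{\mu p^0}$, the same bound holds with $1/8$ in place of $3/8$. On $\{|p|,|p'|\ge R\}$ this majorant defines an operator of norm $O(1/R)$, by Schur's test. On the complement it is square integrable. The conjugate of $k_1$ also has a square integrable majorant independent of $\mu$. Up to an error of norm $\eta/2$, we may thus restrict the kernel to a bounded set. There the weights are bounded, and we approximate the kernel in $L^2$ by a finite sum of products.
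\end{proof}

\begin{proof}[Proof of Lemma \ref{Lco}]
Write $f=\sqrt J\psi$. The symmetries of \eqref{delta} show that $L$ is symmetric, with quadratic form
$$\frac\sigma4\int dp\,dq\,d\omega\ \vm J(p)J(q)\big(\psi(p)+\psi(q)-\psi(p')-\psi(q')\big)^2 .$$
Since $K$ is compact, $L$ has a spectral gap above its null space. It remains to identify the collision invariants $\psi$.

The Lorentz group acts transitively on the cone and preserves the invariants. After convolution on the group we may assume that $\psi$ is smooth. Then $\psi(p)+\psi(q)=\Phi(p^\mu+q^\mu)$, with $\Phi$ smooth on the future timelike vectors. Differentiating once in $p$ and once in $q$ gives $\partial^2\Phi(v,w)=0$ whenever $v$ is Lorentz orthogonal to $p^\mu$ and $w$ to $q^\mu$.

Work in the rest frame of $p^\mu+q^\mu$, where the direction of $p$ is arbitrary, and let $e$ be a spatial vector orthogonal to $p$. The choices $(v,w)=(e,e)$, $(e,q^\mu)$, $(p^\mu,q^\mu)$ show in turn that the spatial, mixed and temporal components of $\partial^2\Phi$ vanish. So $\Phi$ is affine, and $\psi$ is a combination of $1$, $p^i$ and $p^0$.
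\end{proof}

\begin{proof}[Proof of Lemma \ref{Len}]
Take moments in \eqref{lin}. Using \eqref{ES} and $\tr k=0$, we find $\partial_t\bar{\mathsf n}=0$ and
\begin{equation}\label{cons}
\partial_tr=-\dv j,\qquad \partial_tj=-\dv\Pi-\nabla\big(\tfrac13r+2\phi\big).
\end{equation}
We have $\nabla\mathcal H_1\subset\mathcal C$, $\dv\mathcal C\subset\mathcal H_1$, and $(\Pi,\nabla W)=0$ for $W\in\mathcal C$. Hence the conditions which define $\mathbb X$ are preserved.

On $\mathbb X$ the function $r$ involves only eigenvalues $l(l+2)\ge8$. Also $\|r\|^2\le6\|f\|^2$, by \eqref{ES}. Consequently
$$\tfrac12\big(r,(\Delta+3)^{-1}r\big)\ge-\tfrac1{10}\|r\|^2\ge-\tfrac35\|f\|^2,$$
and $\mathcal E[U]\approx\|U\|_0^2$.

Directly from \eqref{lin},
\begin{gather*}
\tfrac12\tfrac d{dt}\|f\|^2+(Lf,f)=-(\kappa+\mathcal Mj,\Pi)-(j,\nabla\phi),\\
\tfrac12\tfrac d{dt}\big\{\|\kappa\|^2+\tfrac14(\theta,(2-\Delta)\theta)\big\}=(\kappa,\Pi).
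\end{gather*}
Put $\psi=-\frac12(\Delta+3)^{-1}r$ and $w=\phi+\psi$, so that $\frac23(\Delta+3)w=\frac13r+2\phi$. On the unit sphere $\dv(\frac12\mathcal D\nabla w)=\frac23\nabla(\Delta+3)w$. Thus \eqref{cons} says that $\partial_tj=-\dv(\Pi+\frac12\mathcal D\nabla w)$, and
$$\tfrac12\tfrac d{dt}\|\mathcal Mj\|^2=\big(\mathcal Mj,\Pi+\tfrac12\mathcal D\nabla w\big)=(\mathcal Mj,\Pi)+(j,\nabla w).$$
The three right hand sides add up to
$$(j,\nabla\psi)=(\partial_tr,\psi)=-\tfrac14\tfrac d{dt}\big(r,(\Delta+3)^{-1}r\big).$$
This proves the identity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lobs}]
Write $\mathbf Pf=(a+b\cdot p+c\,p^0)\sqrt J$. By \eqref{ES},
$$\mathsf n=\tfrac12a+\tfrac32c,\qquad r=\tfrac32a+6c,\qquad j=2b .$$
In particular $a$ and $c$ have mean zero. The moment $\Pi$ depends only on $f^\flat$. The kinetic equation in \eqref{lin} is
$$(\partial_t+\hat p^iE_i)\mathbf Pf+p^0\sqrt J\big(k(\hat p,\hat p)+\hat p\cdot\nabla\phi\big)=-(\partial_t+\hat p^iE_i+L)f^\flat .$$
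The left side is $\sqrt J$ times a combination of $1$, $\hat p^i$, $p^0$, $p^i$ and the trace free part of $p^0\hat p\otimes\hat p$. These functions are linearly independent. Three of the coefficients are
$$I_1=\nabla a,\qquad I_2=\partial_tb+\nabla(c+\phi),\qquad I_3=k+\tfrac12\mathcal Db .$$
Let $\mathcal O$ denote the right side of the inequality to be proved. The displayed equation and its time derivative show that $I_1,I_2,I_3$ and $\partial_tI_3$ have norm $\lesssim\mathcal O$.

The Poincar\'e inequality bounds $a$. Since $\dv k=-2b$, we have
$$(I_3,\tfrac12\mathcal Db)=\tfrac14\|\mathcal Db\|^2+2\|b\|^2,$$
so $\|b\|\lesssim\|I_3\|$. In the same way $\|\partial_tb\|\lesssim\|\partial_tI_3\|$.

Next, $\kappa=\Theta I_3$ and $\partial_t\kappa=\Theta\partial_tI_3$. The equation $\frac12(2-\Delta)\theta=\Theta\Pi-\partial_t\kappa$ then gives $\|\theta\|_1\lesssim\mathcal O$.

Finally, $\Delta\phi=r$ implies
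$$(\Delta+6)c=\dv(I_2-\partial_tb)-\tfrac32a .$$
The number $6$ is not an eigenvalue of $-\Delta$. Hence $\|c\|\lesssim\mathcal O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tlin}]
Let $U\in\mathbb X_l$. By Lemma \ref{Len} the semigroup is bounded. So $f^\flat(t)$ differs from its Taylor polynomial of degree two by $O(t^3\ell^3\|U\|_0)$. For $T\le1$, Lemma \ref{Lobs} shows that the root mean square of this polynomial on $[0,T]$ is at least $cT^2\ell^{-1}\|U\|_0$. Choose $T=\eta\ell^{-4}$ with $\eta$ small. Then
$$\int_0^T\|f^\flat\|^2dt\gtrsim T^5\ell^{-2}\|U\|_0^2 .$$
By Lemmas \ref{Lco} and \ref{Len}, the energy decreases by a factor $1-cT^5\ell^{-2}$ in time $T$. Iterating, we get
$$\|e^{t\mathcal L}U\|_0\lesssim e^{-ct/\ell^{18}}\|U\|_0\lesssim\ell^{18d}(1+t)^{-d}\|U\|_0 .$$
Multiply by $\ell^n$, square, and sum over $l$.
\end{proof}

\section{Nonlinear Energy Bounds}\label{sN}

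We now consider a solution of \eqref{EB} in the gauge \eqref{gauge}, with admissible data. From here on $k$ and $\phi$ have their original meaning. For $n\ge10$ put
$$n'=\lfloor n/2\rfloor+5,\qquad q_n=\nn{u}_{n'}\nn{u}_n .$$
Throughout this section we assume that $\lambda(t)\ge5/8$, that $\nn{u}_{10}$ is small, and that $\nn{u}_{n'}\le1$. Constants may depend on $n$.

We write $O_m$ for a term whose norm $\|\cdot\|_m$ is $\lesssim q_n$. Products are estimated by the Leibniz rule. The factors with at most half of the derivatives are placed in $L^\infty_x$ by the Sobolev inequality, and collision terms are bounded by Lemma \ref{Lbil}. In this way an expression which vanishes to second order in $u$ is $O_m$, provided that after $m$ differentiations each of its factors is controlled by $\nn{u}_n$.

By \eqref{V} and \eqref{hev} we can write $\mathcal V=\partial_t+\hat p^iE_i+\mathcal V_1$, where $\mathcal V_1$ is a combination of the fields $Y_i$ and $Z$. Its coefficients are affine in $\hat p$. They are smooth functions of $x$ and of $(\gamma,\nabla\gamma,k,\phi,\nabla\phi,X,\nabla X)$, and they vanish when $u=0$. By \eqref{b}, the Boltzmann equation takes the two equivalent forms
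\begin{gather}
\mathcal VG+\nu G=\mathcal KG-p^0J\fb+\phi(\mathcal K-\nu)G+NQ(G,G),\label{Geq}\\
\mathcal Vf+NLf=-p^0\sqrt J\,\fb-\tfrac12p^0\fb f+NJ^{-1/2}Q(G,G),\label{feq}
\end{gather}
where $\mathcal K=\sqrt JKJ^{-1/2}$. Since $\lambda\ge5/8$, the norm $\|G\|_{n,\lambda}$ controls $n$ derivatives of $f$, with respect to $Y$ and $Z$, with any polynomial weight.

Let $f_\circ$ be the component of $f$ orthogonal to $\mathcal F$. The reduced unknown is
$$U=(\theta,\kappa,f_\circ)=(\Theta\gamma,\Theta k,f_\circ)\in\mathbb X .$$
We put $|z|=|z_+|+|z_-|$. The first lemma recovers the geometry from $U$ and $z_\pm$.

\begin{lemma}\label{Lell}
We have $f=f_\circ+\frac16\bar r\,p^0\sqrt J+f_1$, where $f_1\in\mathcal F$ and $\|f_1\|\lesssim q_{10}$. Moreover
\begin{gather}
k=\kappa+\mathcal Mj+\tfrac13\tau\hb+O_n,\qquad \phi=\Delta^{-1}r+O_{n+2},\label{kphi}\\
\|\gamma+\tfrac13\bar r\,\hb\|_{n+1}+\|X\|_{n+2}\lesssim\|U\|_n+q_n,\label{gX}\\
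|\dot z_\pm\mp\sqrt2\,z_\pm|\lesssim q_{10}.\label{ode}
\end{gather}
\end{lemma}

The second shows that weights and momentum derivatives are controlled by the same quantities.

\begin{lemma}\label{Lw}
There is a functional $\mathcal A_n\approx\|G\|_{n,\lambda}$ such that
\begin{gather}
\frac d{dt}\mathcal A_n^2+c\,\mathcal A_n^2\lesssim\|U\|_n^2+|z|^2+q_n^2,\label{A}\\
\nn{u}_n\lesssim\|U\|_n+|z|+\mathcal A_n+q_n .\label{full}
\end{gather}
\end{lemma}

The third is the estimate without loss of derivatives.

\begin{lemma}\label{Ltop}
There is a functional $\mathcal E_n\approx\|U\|_n^2$ such that
\begin{equation}\label{top}
\frac d{dt}\mathcal E_n\lesssim q_n\nn{u}_n .
\end{equation}
Furthermore $\|\partial_tU-\mathcal LU\|_{n-1}\lesssim q_n$.
\end{lemma}

We also need these estimates for differences.

\begin{lemma}\label{Ldiff}
Let $u^1,u^2$ be two solutions as above, with $\nn{u^i}_{100}$ small and $\int\sup|\fb^i|\,dt\le1/16$. Measure $w=u^1-u^2$ with the exponent
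$$\lambda=\tfrac34-\int_0^t\big(\sup|\fb^1|+\sup|\fb^2|\big)\,ds .$$
Then Lemmas \ref{Lell}, \ref{Lw} and \ref{Ltop} hold for $w$ when $10\le n\le99$, with $q_{10}$ and $q_n$ replaced by
$$\tilde q=\sum_{i=1,2}\big(\nn{u^i}_{55}\nn{w}_{99}+\nn{u^i}_{100}\nn{w}_{55}\big).$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Lell}]
Write $\gamma=\theta+\mathcal L_W\hb+2\psi\hb$, with $W$ orthogonal to the Killing fields and $\psi\perp\mathcal H_1$. The scalar curvature is $6-4(\Delta+3)\psi$ to first order. The linear part of $V$ is $\dv\gamma-\frac12\nabla\tr\gamma$. Thus the Hamiltonian constraint and the condition $V=0$ give
$$-2(\Delta+3)\psi=r+O_{n-1},\qquad(\Delta+2)W=\nabla\psi+O_n .$$
The first equation shows that the $\mathcal H_1$ component of $r$ is $O(q_{10})$ and that $\bar\psi=-\bar r/6+O(q_{10})$. Conservation of \eqref{number} gives $\bar{\mathsf n}+\frac32\bar\psi=O(q_{10})$, so $\bar{\mathsf n}=\bar r/4+O(q_{10})$.

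The momentum constraint and the relation $\tr_hk=\tau$ give
$$\dv k=-j+O_{n-1},\qquad\tr k=\tau+O_n .$$
Hence the $\mathcal C$ component of $j$ is $O(q_{10})$, and the formula for $k$ follows from York's decomposition. The function $\frac16\bar r\,p^0\sqrt J$ has moments $\mathsf n=\bar r/4$, $r=\bar r$ and $j=0$. This proves the claim about $f$. Inverting $\Delta+3$ and $\Delta+2$ above now yields the bound for $\gamma$.

Equation \eqref{lapse} says that $\Delta\phi=r+\dot\tau+O_n$, and by \eqref{gauge} the mean of $\phi$ is $O(q_{10})$. This gives the formula for $\phi$, and also $\dot\tau=-\bar r+O(q_{10})$. Integrating \eqref{feq} against $p^0\sqrt J$ over $x$ and $p$ gives $\dot{\bar r}=-2\tau+O(q_{10})$. These two equations are \eqref{ode}.

For the shift we differentiate $V=0$ in time and use \eqref{hev}. The derivative of $V$ with respect to $h$ in the direction $\dot h$ is
$$\big(\dv_h\dot h-\tfrac12D\tr_h\dot h\big)^c-\dot h^{ab}\big(\Gamma(h)-\Gamma(\hb)\big)^c_{ab}.$$
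For $\dot h=2Nk$ this is $-2j+O_n$, by \eqref{constr}. For $\dot h=\mathcal L_Xh$ we use the covariance of $V$ under diffeomorphisms, together with $\mathcal L_XV=0$. The result is $h^{ab}(\mathcal L_X\Gamma(\hb))^c_{ab}$, which contains no derivatives of $h$ and equals $(\Delta+2)X+O_n$. Therefore $(\Delta+2)X=2j+O_n$. Since $X$ is orthogonal to the Killing fields, \eqref{gX} follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lw}]
In this proof $\|\cdot\|_*$ is the $L^2_{x,p}$ norm with weight $e^{\lambda p^0}$. Let $a_i$ be the sum of $\|Y^\alpha Z^\beta G\|_*^2$ over $|\beta|=i$ and $|\alpha|\le n-i$. Apply $Y^\alpha Z^\beta$ to \eqref{Geq} and put $H=Y^\alpha Z^\beta G$. Then
$$\mathcal VH+\nu H=\mathcal KH+S_1+S_2+S_3 .$$

The term $S_1$ collects the commutators of $Z^\beta$ with $\hat p^iE_i$ and with $\mathcal K$. The first of these replaces at least one $Z$ by a spatial derivative. By \eqref{chain}, the second consists of terms $Q^\pm(Z^{\beta_1}J,Y^\alpha Z^{\beta_2}G)$ with $|\beta_2|<|\beta|$, and their transposes, multiplied by polynomials in $\hat p$. As $\lambda\le3/4$, Lemma \ref{Lbil} gives $\|S_1\|_*^2\lesssim\sum_{i<|\beta|}a_i$.

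The term $S_2$ is $-Y^\alpha Z^\beta(p^0J\fb)$. By Lemma \ref{Lell}, $\|S_2\|_*\lesssim\|U\|_n+|z|+q_n$.

The term $S_3$ contains the commutator with $\mathcal V_1$ and the quadratic terms in \eqref{Geq}. No power of $p^0$ arises in the commutator, so $\|S_3\|_*\lesssim q_n$.

Next use Lemma \ref{LK} with $\mu=\lambda-\frac12$. In the finite rank part we integrate $Z^\beta$ by parts onto the kernel. This gives
$$\|\mathcal KH\|_*\le\tfrac\nu4\|H\|_*+C\|f\|_n .$$
By \eqref{b} and \eqref{lam}, the weight satisfies
$$\mathcal Ve^{2\lambda p^0}=2(\dot\lambda-\lambda\fb)\,p^0e^{2\lambda p^0}\le0 .$$
The divergence of $\mathcal V$ in $(x,p)$ is $O(\nn{u}_{10})$. The $L^2$ estimate for the transport equation therefore yields
$$\dot a_i+\tfrac\nu2a_i\le C\sum_{i'<i}a_{i'}+C\big(\|U\|_n^2+|z|^2+q_n^2\big).$$
We obtain \eqref{A} with $\mathcal A_n^2=\sum_i\eta^ia_i$ and $\eta$ small. Inequality \eqref{full} follows from Lemma \ref{Lell}.
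\end{proof}

\begin{proof}[Proof of Lemma \ref{Ltop}]
{\bf Step 1. The reduced equations.} We use Calder\'on's commutator estimate in the following form \cite{MT}. If $\Theta$ is a classical pseudodifferential operator of order zero and $a\in C^1$, then $[\Theta,a]$ maps $H^{-1}$ to $L^2$, with norm $\lesssim\|a\|_{C^1}$. Our $\Theta$ commutes with the $Y_i$, so the Leibniz rule gives
\begin{equation}\label{comm}
\|[\Theta,a]v\|_{m+1}\lesssim\|a\|_{\lfloor m/2\rfloor+3}\|v\|_m+\|a\|_{m+1}\|v\|_{\lfloor m/2\rfloor+3}.
\end{equation}

Let $X\gamma$ denote the derivative of the components of $\gamma$ along $X$. Equation \eqref{hev} is
$$\partial_t\gamma=2k+\mathcal L_X\hb+2\phi k+X\gamma+O_{n+1}.$$
When $V=0$, the tensor $\Ric(h)$ equals $-\frac12h^{ab}E_aE_b\gamma$ plus a smooth function of $\gamma$ and $\nabla\gamma$. The linear part of $\Ric(h)-2h$ is then $\frac12(\Delta_L-4)\gamma$, where $\Delta_L$ is the Lichnerowicz Laplacian. This operator commutes with $\Theta$, and $\Delta_L=-\Delta+6$ on trace free tensors. Also $S+\Lambda h=2h+\frac13r\hb+\Pi+O_n$. Hence \eqref{kev} is
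$$\partial_tk=-\tfrac12(\Delta_L-4)\gamma+\nabla^2\phi+\tfrac13r\hb+\Pi+\tfrac12(Nh^{ab}-\delta^{ab})E_aE_b\gamma+Xk+O_n .$$

Apply $\Theta$ to both equations. It annihilates $\mathcal L_X\hb$, $\nabla^2\phi$ and $r\hb$. In the quasilinear terms, express $X$ and the $E_a$ through the $Y_i$ and use \eqref{comm}.

In \eqref{feq} we substitute \eqref{kphi} and the decomposition of $f$ from Lemma \ref{Lell}, and we project orthogonally to $\mathcal F$. The projection removes the term $\frac13\tau p^0\sqrt J$. The function $\bar r\,p^0\sqrt J$ is annihilated by $\hat p^iE_i+L$, and it contributes nothing to $j$, $\Pi$ or $\Delta^{-1}r$. The projection onto $\mathcal F$ has finite rank and a smooth kernel, so it turns $\mathcal V_1f$ into a term $O_n$.

Since $\mathcal L$ preserves $\mathbb X$, we arrive at
\begin{equation}\label{red}
\partial_tU-\mathcal LU=\begin{pmatrix}2\phi\kappa+X\theta\\[2pt] \frac12(Nh^{ab}-\delta^{ab})E_aE_b\theta+X\kappa\\[2pt] -\mathcal V_1f_\circ\end{pmatrix}+\begin{pmatrix}O_{n+1}\\[2pt] O_n\\[2pt] O_n\end{pmatrix}.
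\end{equation}
The first column on the right loses one derivative. This proves the last claim of the lemma.

{\bf Step 2. The energy.} Define
$$\mathcal E_n=\sum_{|\alpha|\le n}\Big\{\mathcal E[Y^\alpha U]+\frac14\int(h^{ab}-\delta^{ab})\,E_aY^\alpha\theta\cdot E_bY^\alpha\theta\Big\}.$$
Since $Y^\alpha U\in\mathbb X$ and $\gamma$ is small, Lemma \ref{Len} gives $\mathcal E_n\approx\|U\|_n^2$.

Apply $Y^\alpha$ to \eqref{red} and write $Y^\alpha U=(\theta',\kappa',f')$. The commutators of $Y^\alpha$ with the first column have $\|\cdot\|_0$ norm $\lesssim q_n$. For the third component this uses the momentum derivatives contained in $\|G\|_{n,\lambda}$. So $Y^\alpha U$ solves \eqref{red} with a last column of $\|\cdot\|_0$ norm $\lesssim q_n$.

By Lemma \ref{Len}, the operator $\mathcal L$ contributes $-2(Lf',f')\le0$ to the derivative of $\mathcal E[Y^\alpha U]$. The last column contributes $O(q_n\nn{u}_n)$. So does the term in which $\partial_t$ falls on $h^{ab}$.

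The transport terms $X\theta'$, $X\kappa'$ and $\mathcal V_1f'$ contribute $O(q_n\nn{u}_n)$ to the local part of $\mathcal E_n$, after an integration by parts. The two nonlocal terms of $\mathcal E$ have order $-2$. For them it suffices that the moments of $\mathcal V_1f'$ are $O(q_n)$ in $H^{-1}$. The part of $\frac14(\theta',(2-\Delta)\theta')$ other than $\frac14\sum_a\|E_a\theta'\|^2$ has order one. It likewise tolerates the loss of one derivative.

Up to $O(q_n\nn{u}_n)$, only three terms remain:
$$\int(Nh^{ab}-\delta^{ab})\,\kappa'\cdot E_aE_b\theta'+\int\phi\,E_a\theta'\cdot E_a\kappa'+\int N(h^{ab}-\delta^{ab})\,E_a\theta'\cdot E_b\kappa' .$$
They come from $\|\kappa'\|^2$, from $\frac14\sum_a\|E_a\theta'\|^2$, and from the correction in $\mathcal E_n$, respectively. The last two add up to $\int(Nh^{ab}-\delta^{ab})E_a\theta'\cdot E_b\kappa'$. After an integration by parts this cancels the first, up to $O(q_n\nn{u}_n)$. This proves \eqref{top}.
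\end{proof}

\begin{proof}[Proof of Lemma \ref{Ldiff}]
Subtract the equations used in the three proofs above. The linear terms are unchanged. Each error term is a smooth expression vanishing to second order, possibly involving a commutator \eqref{comm}. The difference of two such terms is a sum of products with one factor from $w$ and at least one from $u^1$ or $u^2$. The same product rule bounds it by $\tilde q$.

The quasilinear terms are those in the first column of \eqref{red}, and $\mathcal V_1G$ in \eqref{Geq}. We split each of them as
$$a^1\partial v^1-a^2\partial v^2=a^1\partial(v^1-v^2)+(a^1-a^2)\partial v^2 .$$
The second part is bounded by $\tilde q$, because $n+1\le100$. The first part is treated as before, with $h^1$ in the definition of $\mathcal E_n$ and with the transport operator of $u^1$. The new exponent $\lambda$ is at least $5/8$, and it satisfies $\dot\lambda-\lambda\fb^1\le0$. It does not exceed the exponent of either solution.
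\end{proof}

\section{Nonlinear Bounds and Slow Decay}\label{sSlow}

We now prove Theorem \ref{main}, except for \eqref{rapid}. By Lemma \ref{Lgauge}, $\nn{u(0)}_{100}\le A\eps$ for some constant $A$. We fix $A$ large enough that this also holds for the data $\mathcal I_\xi$ used in Section \ref{sCodim}. Put
$$m(t)=\nn{u(t)}_{55},\qquad M(t)=\nn{u(t)}_{100}.$$
Then $q_n\le mM$ for $n\le100$, and $q_{10}\le m^2$.

We will choose $\eps\ll\delta_0\ll\delta\ll1$. Let $[0,T)$ be the largest interval on which the solution exists in the gauge \eqref{gauge} and satisfies
\begin{equation}\label{boot}
M(t)\le\delta,\qquad\int_0^tm\,ds\le\delta,\qquad|z_+(t)|<\delta_0 .
\end{equation}
Since $\sup|\fb|\lesssim m$, we have $\int_0^t\sup|\fb|\,ds\le1/16$, and Section \ref{sN} applies. The constants below do not depend on $\delta$ or $\delta_0$.

{\bf Step 1. The high norm.} Let $\mathsf M(t)=\sup_{s\le t}M(s)$. From \eqref{top} and \eqref{ode},
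$$\|U\|_{100}^2\lesssim\eps^2+\delta\,\mathsf M^2,\qquad|z_-|\lesssim\eps+\delta\,\mathsf M .$$
Insert these bounds into \eqref{A} and \eqref{full}. We get $\mathsf M\lesssim\eps+\sup|z_+|+\sqrt\delta\,\mathsf M$, and hence
\begin{equation}\label{high}
\mathsf M(t)\lesssim\eps+\sup_{s\le t}|z_+(s)| .
\end{equation}

{\bf Step 2. The low norm.} Use Duhamel's formula, Theorem \ref{Tlin} with $d=2$, and the last claim of Lemma \ref{Ltop}. Since $55+36\le99$,
\begin{equation}\label{duh}
\|U(t)\|_{55}\lesssim\frac\eps{(1+t)^2}+\int_0^t\frac{m(s)M(s)}{(1+t-s)^2}\,ds .
\end{equation}
By \eqref{ode} the same bound holds for $|z_-|$. Define
$$\mathsf m(t)=\sup_{s\le t}(1+s)^2m(s),\qquad\mathsf z(t)=\sup_{s\le t}(1+s)^2|z_+(s)| .$$
Convolution with $(1+t)^{-2}$ or with $e^{-ct}$ preserves the decay rate $(1+t)^{-2}$. So \eqref{duh}, \eqref{A} and \eqref{full} give $\mathsf m\lesssim\eps+\mathsf z+\delta\,\mathsf m$. Therefore
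\begin{equation}\label{low}
\mathsf m(t)\lesssim\eps+\mathsf z(t).
\end{equation}

{\bf Step 3. The unstable mode.} Let $t_1$ be the first time at which $(1+t)^2|z_+|\ge\eps$, and put $t_1=T$ if there is none. For $t<t_1$, \eqref{low} gives $m\lesssim\eps(1+t)^{-2}$.

Consider now a time $t\ge t_1$ at which $(1+t)^2|z_+(t)|=\mathsf z(t)$. One such time is $t_1$. There \eqref{low} gives $m\lesssim|z_+|$, and \eqref{ode} gives
\begin{equation}\label{grow}
\frac d{dt}|z_+|\ge(\sqrt2-C\delta_0)|z_+|\ge|z_+| .
\end{equation}
So $(1+t)^2|z_+|$ is strictly increasing at every such time. It follows that all times in $[t_1,T)$ have this property. On that interval $z_+$ keeps its sign, $m\lesssim|z_+|$, and \eqref{grow} holds.

Together with \eqref{high}, this shows that $M+\int_0^tm\,ds\lesssim\eps+\delta_0$ on $[0,T)$. The first two conditions in \eqref{boot} are thus strictly improved. By Lemma \ref{Lgauge}, either $T=\infty$, or the solution extends beyond $T$ and $|z_+(T)|=\delta_0$.

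{\bf Step 4. The alternatives.} Suppose that $T<\infty$. At $t_*=T$, \eqref{duh} gives $\|U\|_{55}+|z_-|\lesssim\eps+\delta_0^2$. We have $\tau=\frac12(z_++z_-)$ and $\bar r=(z_--z_+)/\sqrt2$. So $(\mathrm E_\pm)$ follows from \eqref{kphi} and \eqref{gX}.

Suppose that $T=\infty$. Then \eqref{grow} excludes $t_1<\infty$. Hence $m\lesssim\eps(1+t)^{-2}$, and $M\lesssim\eps$ by \eqref{high}. Along a causal geodesic, the energy $p^0$ measured by the unit normal satisfies
$$\Big|\frac{dp^0}{dt}\Big|\lesssim(|k|+|\nabla N|)\,p^0\lesssim m\,p^0 .$$
So $p^0$ is bounded. The derivative of $t$ with respect to an affine parameter is $p^0/N$, and the slices are compact. The geodesic is therefore future complete. In particular the gauge covers the whole maximal future development. \qed

\section{Nonlinear Rapid Decay}\label{sRapid}

We prove \eqref{rapid} for a solution which satisfies the other bounds in $(\mathrm S)$. All of its norms are finite on bounded time intervals, so only large times matter. Constants may now depend on the solution.

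Suppose that, for some $n\ge100$,
\begin{equation}\label{ind}
\nn{u}_n=O(1),\qquad\nn{u}_{n'}=O(t^{-2}).
\end{equation}
This holds for $n=100$. Then $q_n=O(t^{-2})$, and Duhamel's formula with Theorem \ref{Tlin} gives $\|U\|_{n-37}=O(t^{-2})$. By \eqref{A} and \eqref{full}, also $\nn{u}_{n-37}=O(t^{-2})$.

Since $(n+1)'\le n-37$, the norm $\nn{u}_{(n+1)'}$ is $O(t^{-2})$. After a sufficiently late time it is as small as we like, and so is its time integral. Starting from that time, Step 1 of Section \ref{sSlow} applies at order $n+1$ and shows that $\nn{u}_{n+1}$ is bounded. Thus \eqref{ind} holds for $n+1$. By induction every norm $\nn{u}_n$ is $O(t^{-2})$.

We finish by doubling the rate, as in the last step of \cite{S}. Suppose that every norm is $O(t^{-d})$ with $d\ge2$. Then every $q_n$ is $O(t^{-2d})$. Theorem \ref{Tlin} and Duhamel's formula give $\|U\|_n=O(t^{-2d})$ for all $n$. Equation \eqref{ode} gives the same rate for $z_-$. Since $z_+$ is bounded, it also gives
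\begin{equation}\label{back}
|z_+(t)|\lesssim\int_t^\infty e^{-\sqrt2(s-t)}q_{10}(s)\,ds=O(t^{-2d}).
\end{equation}
By Lemma \ref{Lw}, every norm $\nn{u}_n$ is $O(t^{-2d})$. This completes the proof of Theorem \ref{main}. \qed

\section{The Codimension of the Stable Set}\label{sCodim}

Here we prove Theorem \ref{codim}. The data $\mathcal I_\xi$ all have the same metric, so we use the same initial coordinates for all of them. Let $u^\xi$ be the corresponding solution. From the definition of $\mathcal I_\xi$,
\begin{equation}\label{zxi}
z_+^\xi(0)=z_+^0(0)+\xi-\frac{2\tau\xi+\xi^2}{3\sqrt2},\qquad|z_+^0(0)|+|\tau|\lesssim\eps .
\end{equation}
Choose $C_1$ so that $\pm z_+^\xi(0)\ge\eps$ for $\xi=\pm C_1\eps$. By Step 3 of Section \ref{sSlow}, these two endpoints satisfy $(\mathrm E_\pm)$.

For two parameters in $[-C_1\eps,C_1\eps]$ let $w=u^{\xi_1}-u^{\xi_2}$. By Lemma \ref{Ldiff} applied to \eqref{full},
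$$\nn{w(0)}_{99}\lesssim|\xi_1-\xi_2| .$$

{\bf Step 1. Existence.} As long as both solutions obey \eqref{boot}, we have $\tilde q\lesssim\delta\nn{w}_{99}$. Lemma \ref{Ldiff} and Gronwall's inequality then give
$$\nn{w(t)}_{99}\le Ce^{Ct}|\xi_1-\xi_2| .$$
If $\xi_1$ satisfies $(\mathrm E_+)$, there is a time before $t_*$ at which $(1+t)^2z_+>\eps$. For $\xi_2$ close to $\xi_1$, the second solution obeys \eqref{boot} up to that time and satisfies the same strict inequality there. By Step 3 of Section \ref{sSlow}, it too satisfies $(\mathrm E_+)$.

Thus $(\mathrm E_+)$ is an open condition on $\xi$, and so is $(\mathrm E_-)$. Both occur, and the interval is connected. Hence some $\xi_*$ satisfies $(\mathrm S)$.

{\bf Step 2. Uniqueness.} Suppose that $\xi_1$ and $\xi_2$ both satisfy $(\mathrm S)$. Then
$$\mathsf D=\sup_{t\ge0}\big\{(1+t)^2\nn{w}_{55}+\nn{w}_{99}\big\}$$
is finite, and $\tilde q\lesssim\eps\,\mathsf D(1+t)^{-2}$. Let $U[w]$ and $z_\pm[w]$ be the differences of the corresponding quantities. As in \eqref{back},
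\begin{equation}\label{zw}
|z_+[w](t)|\lesssim\eps\,\mathsf D(1+t)^{-2}.
\end{equation}
Inequality \eqref{top} for $w$, together with Duhamel's formula, gives
\begin{gather*}
\|U[w]\|_{99}^2\lesssim|\xi_1-\xi_2|^2+\eps\,\mathsf D^2,\\
\|U[w]\|_{55}+|z_-[w]|\lesssim\big(|\xi_1-\xi_2|+\eps\,\mathsf D\big)(1+t)^{-2}.
\end{gather*}
By \eqref{A} and \eqref{full} for $w$, at orders $55$ and $99$, we obtain $\mathsf D\lesssim|\xi_1-\xi_2|+\sqrt\eps\,\mathsf D$. Hence $\mathsf D\lesssim|\xi_1-\xi_2|$.

Now \eqref{zw} gives $|z_+[w](0)|\lesssim\eps|\xi_1-\xi_2|$, while \eqref{zxi} gives $|z_+[w](0)|\ge\frac12|\xi_1-\xi_2|$. Therefore $\xi_1=\xi_2$.

The interval on either side of $\xi_*$ is covered by the two disjoint open conditions $(\mathrm E_\pm)$. Only one of them can occur on each side, and the endpoints determine which. \qed

\appendix
\section{The Local Cauchy Problem and the Gauge}

Call $F$ \emph{regular} if near each spacetime point there is $\lambda>0$ such that
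$$e^{\lambda p^0}\partial^\alpha Z^\beta F\in L^\infty_tL^2_{x,p}\quad\text{for all }\alpha,\beta .$$
A smooth change of orthonormal frame changes $p^0$ by a locally bounded factor. So this notion does not depend on the frame.

\begin{proposition}\label{Ploc}
Smooth data on $\mathbb S^3$ which satisfy the constraints, with $F_0\ge0$ regular, have a maximal future globally hyperbolic development. It is smooth and unique up to isometry, and $F\ge0$ is regular. If $\|h-\hb\|_{11}+\|k\|_{10}+\|F_0-J\|_{10,5/8}$ is small, the development contains a collar of the initial surface of a fixed size.
\end{proposition}

\begin{proof}
We work in local wave coordinates, with the data cut off outside a coordinate ball. The reduced Einstein equations are quasilinear wave equations for $g$. Their source is a moment of $F$ multiplied by a smooth function of $g$. Choose the frame by the Gram-Schmidt process, starting from the unit normal. The Boltzmann equation then has the form $\mathcal VF=NQ(F,F)$, as in \eqref{V}, with coefficients that are smooth functions of $(g,\partial g)$.

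Take $\lambda(t)=\lambda_0-A_0t$, with $A_0\ge\lambda_0\sup|\fb|$. Then $\mathcal Ve^{2\lambda p^0}\le0$. Put
$$\mathcal W_n=\|g-\eta\|_{H^{n+1}}+\|\partial_tg\|_{H^n}+\|F\|_{n,\lambda},$$
where $\eta$ is the Minkowski metric and coordinate derivatives replace the $Y_i$. We commute the transport equation as in the proof of Lemma \ref{Lw}, and we bound all collision terms by Lemma \ref{Lbil}. Combined with the energy inequality for the wave equation, this gives
$$\mathcal W_n(t)\le C_n\mathcal W_n(0)+\int_0^tC_n(\mathcal W_{n'})\,\mathcal W_n\,ds,\qquad n\ge10 .$$

Now iterate, solving at each step a linear wave equation and a linear transport equation. The iterates are bounded in $\mathcal W_{10}$ on a time interval determined by $\mathcal W_{10}(0)$ and $\lambda_0$. Their differences contract in $\mathcal W_0$, and the same estimate gives uniqueness. Since $n'<n$ for $n\ge11$, all higher norms stay bounded on that interval. The operator $Q$ is local in $(t,x)$, and $\mathcal V$ projects to a causal vector. So the estimates also hold in domains of dependence.

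For the negative part $F_-$ we have
$$\tfrac12\mathcal V(F_-^2)\le NF_-\big\{Q^+(|F|,F_-)+Q^+(F_-,|F|)+Q^-(F_-,|F|)\big\}.$$
Lemma \ref{Lbil} and Gronwall's inequality give $F_-=0$.

Because $\int pQ\,dp=0$ and $\int p^0Q\,dp=0$, the tensor $T$ is divergence free. The wave coordinate conditions therefore satisfy the usual homogeneous wave equation, and they propagate by the constraints. We have proved local existence and local geometric uniqueness. These are the two properties from which Choquet-Bruhat and Geroch \cite{CBG} construct the maximal development.
\end{proof}

\begin{lemma}\label{Lgauge}
For admissible data of small size $\eps$, the gauge \eqref{gauge} can be imposed on some interval $[0,T]$, and $\nn{u(0)}_{100}\lesssim\eps$. If it holds on $[0,T)$ with $T<\infty$, $\nn{u}_{100}\le\delta$ and $\lambda\ge5/8$, where $\delta$ is small, then it extends beyond $T$. All the norms $\nn{u}_n$ are locally bounded and have no upward jumps in time.
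\end{lemma}

\begin{proof}
Consider graphs over a slice of constant mean curvature. The linearization of the equation for a graph with constant mean curvature $\tau+s$ is
$$(w,s)\mapsto\Delta_hw-(|k|_h^2+r)w-s .$$
The potential is small, so this map is invertible when the mean of $w$ is prescribed. The implicit function theorem gives a smooth one parameter family of such graphs. With the normalization in \eqref{gauge}, the lapse solves \eqref{lapse} and is close to $1$. The graphs therefore form a foliation.

The condition $V=0$ says that the identity map from $(\mathbb S^3,h)$ to $(\mathbb S^3,\hb)$ is harmonic. At $h=\hb$ the linearized tension field is $\Delta+2$, whose kernel and cokernel are the Killing fields. So for $h$ near $\hb$ there is a diffeomorphism $\Phi$ near the identity whose tension field is $W\circ\Phi$, for some Killing field $W$. It depends smoothly on $h$.

The Dirichlet energy is invariant under rotations of the target. Hence the tension field is orthogonal to $W\circ\Phi$, which forces $W=0$. We use $\Phi$ as the spatial coordinate map on each leaf. A time dependent rotation, found by solving an ordinary differential equation, makes $X$ orthogonal to the Killing fields.

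On the initial slice $\Phi$ is within $O(\eps)$ of the identity in $H^{102}$. So the size of the data changes by at most a constant factor. The elliptic equations in the proof of Lemma \ref{Lell} then bound $\phi$ and $X$ by $O(\eps)$ in $H^{102}$.

For the continuation, apply Proposition \ref{Ploc} to a leaf just before $T$. The later leaves have bounded lapse and bounded $\nabla N$ and $k$. They are thus uniformly spacelike graphs in a compact part of the smooth collar. By elliptic regularity, these leaves and their harmonic maps converge smoothly as $t\uparrow T$. The construction above can be restarted at the limiting leaf.

Finally, on the resulting smooth metric, solve the Boltzmann equation by the iteration of Proposition \ref{Ploc}, now with the exponent \eqref{lam}. This is possible as long as $\|F\|_{10,\lambda}$ is bounded, and by uniqueness the result is $F$. The transport estimates show that all weighted norms are locally bounded and have no upward jumps.
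\end{proof}

\end{document}
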